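\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\NN{\mathbb{N}}
\def\OO{\mathcal{O}}
\def\W{\mathcal{W}}
\def\A{\mathcal{A}}
\def\V{\mathcal{V}}
\def\MM{\mathscr{M}}
\def\UU{\mathbf{U}}
\def\TT{\mathbf{T}}
\def\DD{\mathbf{D}}
\def\p{\mathfrak{p}}
\def\n{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Fr{\mathrm{Fr}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\ho{\widehat{\otimes}}

\begin{document}

\title{Rigidity of $p$-adic families of Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

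\begin{abstract}
Calegari and Mazur conjectured that a Bianchi newform moves in a $p$-adic family of parallel weight only if it has complex multiplication or is a twist of a base change. We prove this for every newform and all split primes outside a set of density zero. More precisely, for every split prime $p\geq5$ we show that the two $U$-eigenvalues above $p$ differ by a root of unity on every parallel family, ordinary or not. There is no hypothesis on the level or on the residual representation. The main ingredient is a Manin--Mumford theorem for the infinite fern near the boundary of weight space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The refined families of Bella\"iche and Chenevier are families of $p$-adic Galois representations with a Zariski dense set of crystalline points, whose weights and Frobenius eigenvalues vary analytically. Building on the work of Kisin, Liu \cite{Liu} proved that they are triangulated over a dense open subspace, and described the points of the eigencurve where the triangulation degenerates. The global examples come from eigenvarieties on which classical points are dense. For groups with discrete series this density is the rule. For other groups it is expected to fail, unless the family is a functorial transfer. This expectation was formulated by Calegari and Mazur \cite{CM} for $\GL_2$ over number fields, and by Ash, Pollack and Stevens \cite{APS} for $\GL_3$ over $\Q$.

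The basic case is $\GL_2$ over an imaginary quadratic field. The cuspidal eigenvariety is then a curve over a two-dimensional weight space, while cusp forms exist only in parallel weight. The Calegari--Mazur conjecture predicts that the only cuspidal components lying over the parallel line are the CM components and the twists of base changes; see \cite{BSW} for this form of the conjecture. Calegari and Mazur verified it for a $3$-adic Hida algebra over $\Q(\sqrt{-2})$. Serban \cite{Se} gave a criterion which, together with computations of spaces of cusp forms, settles further examples. We know of no earlier unconditional result that applies to an arbitrary newform.

In this paper we prove the conjecture for an arbitrary newform at almost all split primes. We study a family through the Galois conjugates of its classical points, as Hida does in his work on Hecke fields \cite{Hi2}. Even for a Hida family these conjugates can have any slope. So the first and main step is to control all cusp forms of all slopes near the boundary of weight space. The second step is a short argument with the product formula.

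We now state the results and explain the method.

\subsection{Rigidity of Bianchi families}

Let $F$ be an imaginary quadratic field, let $p\geq5$ be a prime which splits as $\p\p'$ in $F$, and let $\n$ be an ideal prime to $p$. Let $\mathcal{E}$ be the eigenvariety of $\GL_2/F$ of tame level $\n$ \cite{Han,BSW}. It lies over the space of characters of $(\OO_F\otimes\Zp)^\times$. By a \emph{parallel family} we mean an irreducible closed curve in $\mathcal{E}$ whose weights factor through the norm to $\Zp^\times$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro-main}
On every parallel family, the function $U_\p/U_{\p'}$ is constant, and its value is a root of unity.
\end{theorem}

Call a cohomological Bianchi newform \emph{genuine} if it has no complex multiplication and is not a twist of a base change from $\Q$.

\begin{cor}[Corollary \ref{cor:main}]
Let $f$ be a genuine newform. For all split primes $p$ outside a set of density zero, no $p$-stabilization of $f$ lies on a parallel family. For these $p$, a Hida family through $f$ contains only finitely many cuspidal classical points of any given level.
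\end{cor}

The criterion can be tested at each prime. For example, let $f$ correspond to an elliptic curve over $F$ with good ordinary reduction at $\p$ and $\p'$. If the two reductions are not isogenous over $\overline{\mathbb{F}}_p$, then no Hida family through $f$ is parallel.

We do not obtain the whole conjecture. We say nothing about $p\leq3$, about non-split primes, or about the primes at which Hecke roots of $f$ at $\p$ and $\p'$ happen to differ by a root of unity. Nor do we treat classical points of unbounded level on non-parallel families.

\subsection{Cusp forms with deep nebentypus}

We say that a form has \emph{weight $k\geq1$} if it contributes to cohomology with coefficients in $\mathrm{Sym}^{k-1}\otimes\overline{\mathrm{Sym}}{}^{k-1}$. Thus elliptic curves have weight $1$. Let $\psi$ be a character of $1+p\Zp$ of order $p^r>1$. Let $\mathcal{S}(k,\psi)$ be the set of cuspidal eigenforms of weight $k$ and level $\Gamma_1(\n p^{r+1})$ whose nebentypus is $(\psi,\psi)$ on $(1+p\Zp)^2$. For such a form write $a(f),a'(f)$ for the eigenvalues of $U_\p,U_{\p'}$, and put $u(f)=a(f)/a'(f)$.

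\begin{theorem}[Theorems \ref{thm:slopes} and \ref{thm:finite}]
There is a constant $C$ such that, for $r>C$, the set $\{u(f):k\geq1,\ f\in\mathcal{S}(k,\psi)\}$ is finite, and the valuation of $u(f)$ lies in $[-Cp^{-r},Cp^{-r}]$ as soon as $k$ is large.
\end{theorem}

\subsection{A Manin--Mumford theorem for the infinite fern}

By the halo theorem of Liu, Wan and Xiao \cite{LWX}, near the boundary of weight space the eigencurve is a union of finite covers indexed by an integer $m$. The operator $\theta^k$ identifies a fibre of one cover with a fibre of another. These are among the points at which the triangulation degenerates \cite[\S4.5]{Liu}, and at which two leaves of the infinite fern of Gouv\^ea and Mazur \cite{GM} cross. A Hecke operator therefore gives bounded functions $f_m(q)$ of the weight $q$ such that
\begin{equation}\label{eq:node}
f_{m+kp^{r-1}}(\zeta\gamma^k)=f_m(\zeta\gamma^{-k}),
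\end{equation}
where $\gamma=1+p$ and $\zeta$ has order $p^r$. We call such a sequence a \emph{fern function}.

In \S2 we show that \eqref{eq:node} forces $f_m(q)$ to be $p$-adically analytic in $m$, and that fern functions are locally the bounded functions on a smooth surface. The relation \eqref{eq:node} is preserved by $q\mapsto q^p$ and by $q\mapsto\xi q$ for $\xi\in\mu_{p^\infty}$. So this surface has a Frobenius and an action of $\mu_{p^\infty}$, although it is not a group.

Bianchi cusp forms give points on a hypersurface in the product of two such surfaces. Galois conjugation shows that the closure of these points is stable under $\mu_{p^\infty}$. This is the idea that Monsky \cite{Mo} used for formal tori, and that Serban \cite{Se} applied to weight space. In \S3 we classify the invariant subvarieties that arise. The outcome (Theorem \ref{thm:MM}) is that the two indices of a cusp form differ by a bounded amount. In \S4 we construct the hypersurface from the theory of Pa\v{s}k\=unas \cite{Pa}, and finish with a discriminant estimate like that of Bombieri and Zannier \cite{BZ}.

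\section*{Notation and conventions}

Throughout, $p\geq5$, $v(p)=1$, $\gamma=1+p$, $0\in\NN$, and $\omega$ is the Teichm\"uller character. We fix $\overline{\Q}\subset\overline{\Q}_p$. Coefficients lie in a finite extension $L$ of $\Qp$, with integers $\OO$ and uniformizer $\varpi$, which we enlarge when necessary. The letter $C$ denotes a constant that may change from line to line.

A root of unity of order $p^r$ has \emph{level} $r$. We write $w=q-1$ and
\[
\W_h=\{q:0<v(w)<p^{-h}\}.
\]
If $\zeta$ has level $r\geq1$ and $k\in\Zp$, then $v(\zeta\gamma^k-1)=1/(p^{r-1}(p-1))$. So $\zeta\gamma^k\in\W_h$ if and only if $r>h$. The phrase \emph{near the boundary} means on $\W_h$ for large $h$.

For an analytic function $f$ on $\W_h$, let $v_s(f)$ be its minimal valuation on the circle $v(w)=s$. This is a concave function of $s$. Let $\OO^\dagger$ be the ring of germs of analytic functions near the boundary whose Laurent coefficients lie in $\OO$. For such a function, concavity gives
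\begin{equation}\label{eq:concave}
v_s(f)\geq(s/s_0)\,v_{s_0}(f)\qquad(s\leq s_0).
\end{equation}
Hence $f\in\OO^\dagger$ if and only if $|f|\leq|w|^{-C}$ near the boundary. If $f\in\OO^\dagger$ is not divisible by $\varpi$, then it is a unit, and $|f|=|w|^d$ near the boundary for some $d\in\mathbb{Z}$.

\section{Preliminaries}

\subsection{The halo of a projective module}

Let $G=\GL_2(\Qp)$, let $K=\GL_2(\Zp)$, and let $I$ be the Iwahori subgroup. Fix a continuous character $\chi:\Qp^\times\to\OO^\times$. A \emph{module} is a compact $\OO[[K]]$-module $M$ with a compatible action of $G$ and central character $\chi^{-1}$. We write $M^*$ for its continuous $L$-valued dual. We call $M$ \emph{finite projective} if it is finitely generated and projective among $\OO[[K]]$-modules with this central character.

A character $(\delta_1,\delta_2)$ of the diagonal torus of $K$ with $\delta_1\delta_2=\chi$ is determined by
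\[
\epsilon=\delta_1|_{\mu_{p-1}},\qquad q=\gamma\cdot(\delta_1\delta_2^{-1})(\gamma).
\]
For finite projective $M$, let $S_{\epsilon,q}(M)$ be the space of continuous $I$-maps from $M$ to the locally analytic induction of $(\delta_1,\delta_2)$ to $I$. These are overconvergent forms in the sense of Buzzard; see \cite{LWX,LTXZ}. They carry the operator $U$, normalized so that its slopes are nonnegative. For $k\geq1$ and $\zeta$ of level $r\geq1$ we have the following standard facts.

\begin{enumerate}
\item[(H1)] The map $\theta^k=(d/dz)^k:S_{\epsilon,\zeta\gamma^k}(M)\to S_{\epsilon\omega^{-k},\zeta\gamma^{-k}}(M)$ satisfies $\theta^kU=p^kU\theta^k$, and is surjective on finite slope parts. Its kernel is the space of classical forms, which come from vectors of $M^*$ that are locally algebraic up to twist. In particular, forms of slope less than $k$ are classical.
\item[(H2)] Classical eigenforms come from irreducible principal series. The Atkin--Lehner involution matches the classical forms of slope $s$ in $S_{\epsilon,\zeta\gamma^k}(M)$ with those of slope $k-s$ in $S_{\chi\epsilon^{-1}\omega^{k-1},\zeta^{-1}\gamma^k}(M)$.
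\end{enumerate}

The \emph{reduced slope} of a $U$-eigenvalue $a$ in weight $q\in\W_0$ is $v(a)/((p-1)v(w))$. At $q=\zeta\gamma^k$ it equals $p^{r-1}v(a)$. The next result is the halo theorem \cite[Theorem 1.3]{LWX} with a parameter.

\begin{prop}\label{prop:halo}
Let $P$ be a module with an endomorphism $\lambda$. Suppose that $P/\lambda$ is finite projective and that $P\cong(P/\lambda)[[\lambda]]$ over $\OO[[K]][[\lambda]]$. Fix $\epsilon$. In the spectral variety of $U$ over $\W_0\times\{|\lambda|<1\}$, the loci where the reduced slope equals an integer $m$, or lies in $(m,m+1)$, are open and closed. They are finite and flat over the base.
\end{prop}

\begin{proof}
We recall the argument of \cite[\S3]{LWX}. Choose a projective $K$-module whose sum with $P/\lambda$ is free. Its restriction to $I$ is isomorphic to its conjugate under the normalizer of $I$. Since $p$ is odd, the action extends to this normalizer, and hence to $G$ by amalgamation. So we may assume that $P/\lambda$ is free over $I$ modulo the centre, of rank $t$ say.

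The Mahler basis estimate of \cite[\S3]{LWX} concerns the action of individual matrices, so it applies to $P$. It shows that the $n$-th coefficient of $\det(1-XU)$ lies in $w^{\ell(n)}R$, where
\[
R=\OO[[w,p/w,\lambda]],\qquad \ell(n)=\sum_{i<n}\big(\lfloor i/t\rfloor-\lfloor i/pt\rfloor\big).
\]
Take $\lambda=0$ and $q=\zeta\gamma^m$, with $\zeta$ of level $1$ and $m\geq1$. The classical space has dimension $mpt$. By (H2), the sum of the slopes on this space and on its Atkin--Lehner partner is $m^2pt=2\ell(mpt)v(w)$. So the Newton polygon meets the lower bound at $n=mpt$, where that bound has slope $m(p-1)v(w)$.

It follows that a suitable power of $w$ times $\det(1-Xw^{-m(p-1)}U)$ has coefficients in the local ring $R$, with nonzero polynomial reduction. This is also clear for $m=0$. The first and last unit coefficients count, at every point of the base, the reduced slopes which are $<m$ and $\leq m$ respectively. These numbers are therefore constant, which proves the proposition.
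\end{proof}

\subsection{Blocks}\label{ss:blocks}

Let $\mathfrak{B}$ be a block of smooth locally admissible $\OO$-torsion representations of $G$ with central character $\chi$. Assume that its irreducible objects are absolutely irreducible. Let $P$ be the sum of the projective envelopes of their duals, let $E=\End(P)$, and let $Z$ be the centre of $E$. For an irreducible mod $\varpi$ representation $\sigma$ of $K$, put $P(\sigma)=\Hom_K(P,\sigma^\vee)^\vee$. We use the following results.

\begin{enumerate}
\item[(P1)] The functor $\Hom(P,-)$ is an equivalence between the duals of objects of $\mathfrak{B}$ and compact right $E$-modules \cite{Pa}. The same holds for $G\times G$, with a pair of blocks, $P\ho P'$ and $E\ho E'$; see \cite[Appendix B]{GN}.
\item[(P2)] The ring $Z$ is isomorphic to $\OO[[z_1,z_2,z_3]]$ or to $\OO[[z_1,\dots,z_4]]/(z_1z_2-z_3z_4)$. The ring $E$ is finite and torsion-free over $Z$, and generically central simple. See \cite[Theorem 1.5, \S\S6, 8--10]{Pa} and the presentations collected in \cite{JNW}.
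\item[(P3)] The module $P$ is projective over $K$ \cite{EP}. Each $P(\sigma)$ is a finite $Z$-module which is zero or Cohen--Macaulay of dimension one. Indeed, it is finite free over a completion of the Hecke algebra of $\sigma$, because the compact induction of $\sigma$ is free over that algebra \cite{BL} and $P^\vee$ is injective.
\item[(P4)] The locally algebraic principal series attached to a classical form of weight $\zeta\gamma^k$ and slope in $(0,k)$ has an admissible, irreducible and non-ordinary universal unitary completion $\Pi$ \cite{BB}. If $\Pi$ belongs to $\mathfrak{B}$, then $Z$ acts on it through a point $z$ of characteristic zero at which $E$ is Azumaya, and $P^*[z]$ is a sum of copies of $\Pi$ \cite{Pa}.
\end{enumerate}

We also use the following consequence of the structure of projective modules over a semilocal ring. Let $Q$ be projective over $K$ or $K\times K$, and let $g$ be a topologically nilpotent endomorphism which is injective on every $Q(\sigma)$. Then $Q/g$ is projective and $Q\cong(Q/g)[[g]]$. Moreover, $Q$ is finitely generated if and only if all $Q(\sigma)$ are finite-dimensional.

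\begin{prop}\label{prop:x}
There are analytic functions $x_m$ on $\W_0$, for $m\in\NN$, such that $|x_m-1|<1$, $x_0(q)=q$, and \eqref{eq:node} holds for all $m,k\in\NN$ and $r\geq1$.
\end{prop}

\begin{proof}
Take $\chi=1$. Choose an irreducible principal series in a generic block whose $K$-socle $\sigma_0$ has dimension different from $1$ and $p$. Let $P_0$ be the projective envelope of its dual. The ring $\End(P_0)$ is commutative and local. It surjects onto the ring $\OO[[q-1,U-u_0]]$, where $u_0\in\OO^\times$, and the dual of the ordinary part of $P_0^\vee$ is free of rank one over this quotient \cite[Proposition 7.1, Corollaries 7.2 and 8.7]{Pa}.

Lift $q$ and $U-u_0$ to endomorphisms $\mathbf{x}$ and $\lambda$. The only nonzero $P_0(\sigma)$ is $P_0(\sigma_0)\cong(\OO/\varpi)[[\lambda]]$. So $M=P_0/\lambda$ is finite projective. Its forms of slope zero have rank one for a single $\epsilon=\epsilon_0$, and vanish for all other $\epsilon$.

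Consider the part of $S_{\epsilon_0\omega^m,q}(M)$ of reduced slope exactly $m$. It is a vector bundle on $\W_0$ by Proposition \ref{prop:halo}. For $m\geq1$, we compute its rank at $q=\zeta\gamma^m$ with $\zeta$ of level $1$. By (H1) it surjects onto a space of slope zero and dimension one. By (H2) the kernel has the dimension of a space of slope zero with $\epsilon=\epsilon_0^{-1}\omega^{-1}$. This differs from $\epsilon_0$ because $\omega$ is not a square. So the rank is one. Let $x_m$ be the eigenvalue of $\mathbf{x}$ on this line bundle. Then \eqref{eq:node} follows from (H1).
\end{proof}

\section{Fern functions}

\subsection{Interpolation in the index}

\begin{defn}
A \emph{fern function of depth $h$} is a sequence $(f_m)_{m\in p^h\NN}$ of analytic functions on $\W_h$, with $|f_m|\leq|w|^{-C}$ uniformly in $m$, which satisfies \eqref{eq:node} for all $k\in\NN$ and $r>h$. A \emph{fern function of two variables} is a sequence $f_{m,m'}(q,q')$ of analytic functions on $\W_h^2$, bounded by $|ww'|^{-C}$, which satisfies \eqref{eq:node} in $(q,m)$ and in $(q',m')$ separately.
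\end{defn}

\begin{lemma}\label{lem:index}
Let $f$ be a fern function of depth $h$.
\begin{enumerate}
\item[(1)] It extends continuously to $m\in p^h\Zp$, and \eqref{eq:node} then holds for all $k\in\Zp$. Over each closed subannulus of $\W_h$, the function $f_m(q)$ is analytic in $(q,m)$ for $m$ in a small disc around $0$.
\item[(2)] There is $c>0$ such that, on $\W_{h+1}$,
\[
|f_m-f_n|\leq|w|^{-C}\max\big(|p|,|w|^{cp^{v(m-n)}}\big).
\]
\end{enumerate}
The constants depend only on $h$ and on the bound for $f$.
\end{lemma}

\begin{proof}
Fix $\zeta$ of level $h+1$, and put $\Phi(i,j)=f_{p^hj}(\zeta\gamma^{j-i})$ for $i,j\in\NN$. The relation \eqref{eq:node} says that $\Phi$ is symmetric. For fixed $j$, it is a power series in $(\gamma^{j-i}-1)/(\zeta-1)$ with bounded coefficients. The $a$-th difference in $i$ of $(\gamma^{j-i}-1)^n$ is divisible by $p^{\max(a,n)}$. So the $a$-th difference of $\Phi$ in $i$ is $O(\beta^a)$, where $\beta=|p/(\zeta-1)|<1$.

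By symmetry, the Mahler coefficient of $\Phi$ of index $(a,b)$ is $O(\beta^{(a+b)/2})$. By Amice's theorem, $\Phi$ is locally analytic on $\Zp^2$. So is $f_{p^hj}(\zeta\gamma^\kappa)=\Phi(j-\kappa,j)$. Write
\[
f_{p^hj}=\sum_nc_n(q)\binom jn.
\]
Then $|c_n|\leq|w|^{-C}$ on $\W_h$, and the $c_n$ decay exponentially on a fixed disc $D$ around $\zeta$.

We spread this decay to the annulus. Let $g$ be analytic on $\W_h$, with $|g|\leq1$ everywhere and $v(g)\geq N$ on $D$. Put $s_0=v(\zeta-1)$, and let $\nu$ be the number of zeros of $g$ on the circle $v(w)=s_0$. The Newton polygon of $g$ on the residue disc of $\zeta$ gives $v_{s_0}(g)\geq N-C\nu$. The function $v_s(g)$ is nonnegative and concave, and its slope drops by $\nu$ at $s_0$, so $v_{s_0}(g)\geq\nu/C$. Hence $v_{s_0}(g)\geq N/C$. By concavity, a bound of the same shape holds on every closed subannulus.

So the $c_n$ decay exponentially on closed subannuli, which gives (1). By \eqref{eq:concave} we get $|c_n|\leq|w|^{cn-C}$ on $\W_{h+1}$. Since $\binom jn\equiv\binom{j'}n\pmod p$ for $n<p^{v(j-j')}$, this gives (2).
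\end{proof}

In particular, $(f_{m_0+m})_m$ is a fern function for any $m_0\in p^h\Zp$. The same holds in two variables, by the uniformity of the constants. We write $\dot f$ for the derivative of $f$ in $m$ at $m=0$. Differentiating \eqref{eq:node} at $k=m=0$ gives
\begin{equation}\label{eq:dot}
\dot f(\zeta)=-2p^{1-r}\log\gamma\cdot\zeta f_0'(\zeta)
\end{equation}
for $\zeta$ of level $r>h$.

\subsection{Coordinates}

Let $x$ be as in Proposition \ref{prop:x}. If $h$ is large and $m\in p^h\Zp$, then $|x_m(q)-q|<|w|$ on $\W_h$ by Lemma \ref{lem:index}. So $x_m$ is an automorphism of $\W_h$ preserving $|w|$. For a fern function $f$ we put $\tilde f_m=f_m\circ x_m^{-1}$. For distinct $m,n\in p^h\Zp$, put
\[
D_{m,n}(q)=\prod_{h<r\leq v(m-n)+1}\Phi_{p^r}\big(q\gamma^{-(m-n)/p^{r-1}}\big),
\]
where $\Phi_{p^r}$ is the cyclotomic polynomial. By \eqref{eq:node}, applied to $f$ and to $x$, the function $(\tilde f_m-\tilde f_n)\circ x_m$ is divisible by $D_{m,n}$. We now construct a fern function for which it has no other zeros.

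\begin{prop}\label{prop:y}
For large $h$ there is a fern function $y$ of depth $h$ with $y_0=0$ and $\dot y=p\log q$, such that on $\W_h$
\begin{equation}\label{eq:y}
|(\tilde y_m-\tilde y_n)\circ x_m|=|w|^{p^h}|D_{m,n}|\qquad(m\neq n).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Put $B=\dot x/(pq\log q)$. For $n\in\Zp$, let $\beta_s(n)$ be the residue of $Bq^{-n}dq/q$ along a circle in $\W_0$ which separates the roots of unity of level $\leq s$ from the others. By \eqref{eq:dot}, the residue at a root of unity $\zeta$ of level $r$ is $c_0p^{1-r}\zeta^{-n}$, where $c_0=-2(\log\gamma)/p$ is a unit. Summing over $\zeta$ gives
\[
\beta_s(p^i)=\beta_0(p^i)+c_0\big((p-1)i-1\big)\qquad(i<s).
\]
As $\beta_0$ is continuous, we may choose $i$ such that, with $s=i+2$, the difference $\beta_s(p^{i+1})-\beta_s(p^i)$ is a unit. On $\W_s$ put
\[
y_m(q)=x_m(q)-p^{-s}\sum_{\xi\in\mu_{p^s}}\xi^{-1}x_m(\xi q).
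\]
In the notation of $(\varphi,\Gamma)$-modules the last term is $q\varphi^s\psi^s(q^{-1}x_m)$, so it has integral Laurent coefficients. By \eqref{eq:concave}, $y$ is a fern function of depth $s+1$. We have $y_0=0$, so $\eta=\dot y/(p\log q)$ is analytic on $\W_s$ by \eqref{eq:dot}.

Now $\eta/q$ is the difference between $B$ and its average over $\mu_{p^s}$. Hence the residue of $\eta q^{-1-n}dq/q$ equals $\beta_s(n)$ whenever $p^s\nmid n$. By the choice of $i$, we conclude that $\eta\notin\varpi\OO^\dagger$.

\emph{Step 2.} Take $h$ large, put $j=v(m-n)$, and write
\[
(\tilde y_m-\tilde y_n)\circ x_m=\frac{m-n}{p^j}\,\eta_{m,n}D_{m,n}.
\]
Then $\eta_{m,n}$ is analytic on $\W_h$. It has integral coefficients, because $D_{m,n}$ is a unit of $\OO^\dagger$. Fix a circle $v(w)=s_0$ with $p^{-h}/(p-1)<s_0<p^{-h}$, and let $m,n$ tend to $0$. On this circle the left side divided by $m-n$ tends to $\dot y$, by Lemma \ref{lem:index}(1). Also
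\[
p^{h-j-1}D_{m,n}\longrightarrow\prod_{r>h}\frac{\Phi_{p^r}(q)}p=\frac{p^h\log q}{q^{p^h}-1}.
\]
So $\eta_{m,n}$ tends to $(q^{p^h}-1)\eta$ on the circle. Thus $\eta$ lies in $\OO^\dagger$, and it is a unit by Step 1.

By \eqref{eq:concave} there is $H$ such that $|\eta_{m,n}|=|\eta||w|^{p^h}$ on $\W_H$ for all distinct $m,n\in p^H\Zp$. On $\W_H$, the factors of $D_{m,n}$ with $r\leq H$ contribute $|w|^{p^H-p^h}$. It remains to replace $y$ by $y/\eta(x)$ and $h$ by $H$.
\end{proof}

We write $\pi(q,m)=(x_m(q),y_m(q))$, and we also use $x,y$ as coordinates on
\[
U_h=\{(x,y):x\in\W_h,\ |y|<|x-1|^{p^h}\}.
\]
Let $q=\zeta\gamma^k$ with $k\in\Zp$ and $\zeta$ of level $r$. We record three consequences of \eqref{eq:y}.

\begin{enumerate}
\item[(Y1)] We have $y_m(q)=0$ if and only if $m=0$ or $m=kp^{r-1}$. In these cases $x_m(q)$ is $\zeta\gamma^k$ and $\zeta\gamma^{-k}$ respectively.
\item[(Y2)] If $\pi(q,m)=\pi(q,n)$, then $m=n$. For otherwise $k=(m-n)/p^{r-1}\neq0$, and $x_n(\zeta\gamma^{-k})=x_m(q)=x_n(\zeta\gamma^k)$.
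\item[(Y3)] If $v(m)<r-1$, then $|y_m(q)|=|w|^{p^{v(m)+1}}$. Otherwise $|y_m(q)|\leq|p|^r$.
\end{enumerate}

\begin{prop}\label{prop:extension}
For each fern function $f$ there are $H$ and an analytic function $\mathbf{f}$ on $U_H$, bounded by a power of $|x-1|^{-1}$, such that $f_m(q)=\mathbf{f}(\pi(q,m))$ for $q\in\W_H$ and $m\in p^H\Zp$. The germ of $\mathbf{f}$ is unique. The same holds in two variables, on $U_H\times U_H$.
\end{prop}

\begin{proof}
Let $h$ be a large common depth for $f$ and $y$. We interpolate the values $\tilde f_{p^hi}$ at the points $t_i=\tilde y_{p^hi}$ by the Newton series
\[
\mathbf{f}=\sum_{N\geq0}b_N(x)\prod_{i<N}(y-t_i(x)),\qquad b_N=\sum_{i\leq N}\frac{\tilde f_{p^hi}}{\prod_{l\leq N,\,l\neq i}(t_i-t_l)}.
\]
The differences $t_i-t_l$ have simple zeros, at which $\tilde f_{p^hi}=\tilde f_{p^hl}$. No three of the $t_i$ agree at a point, because for fixed $m$ a zero of $D_{m,n}$ determines $n$. So the poles in $b_N$ cancel in pairs, and $b_N$ is analytic on $\W_h$.

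The denominators are units of $\OO^\dagger$, so $b_N$ has integral coefficients. On the circle $v(w)=s_0$ used above, $|t_i-t_l|$ is a constant times $|i-l|$. Therefore $v_{s_0}(b_N)\geq-C(N+1)$. By \eqref{eq:concave}, we get $|b_N|\leq|x-1|^{-C(N+1)}$ on $\W_{h+1}$.

On $U_H$, the formula \eqref{eq:y} gives $|y-t_i|\leq|x-1|^{e_i}$ with $e_i=\min(p^H,p^{v(i)+h+1})$. At least $N/p^j$ of the integers $0\leq i<N$ are divisible by $p^j$. Hence $\sum_{i<N}e_i\geq N(H-h-1)$. So the series converges on $U_H$, with the required bound, once $H>C+h+1$.

The series takes the required values for $m\in p^H\NN$, and so for $m\in p^H\Zp$ by continuity. It is unique because the points $\tilde y_m(x)$ accumulate at $0$. In two variables, we form divided differences in each variable in turn.
\end{proof}

\section{A Manin--Mumford theorem}

\subsection{Germs and their symmetries}

Let $\UU_h\subset U_h\times U_h$ be the open subspace $|x'-x|<|x-1|^{p^h}$. Let $\A$ be the union over $h$ of the rings of analytic functions on $\UU_h$ which are bounded by a power of $|x-1|^{-1}$. This is a ring of convergent power series in $y$, $y'$ and $x'-x$ over the discrete valuation ring $\OO^\dagger$.

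Weierstrass division holds in $\A$, with its usual consequences. The ring is local and Noetherian, with maximal ideal $(\varpi,y,y',x'-x)$. It satisfies the Nullstellensatz and Noether normalization, and quasi-finite maps are finite.

A \emph{germ} is the zero set of an ideal of $\A$ in the rigid space $\UU_h$, considered for $h\to\infty$. Irreducible germs correspond to the primes of $\A$ not containing $p$. They have pure dimension at least one. Curves are finite over the $x$-annulus, and distinct irreducible curves are disjoint near the boundary. We write $\A_V$ for the quotient of $\A$ attached to an irreducible germ $V$. After enlarging $L$, we may always assume that the components of a given germ are geometrically irreducible.

If $f$ is a fern function, then so are $f_m(q^p)$ and $f_m(\xi q)$, for $\xi\in\mu_{p^\infty}$, with a larger depth and over $L(\xi)$. Apply Proposition \ref{prop:extension} to these transforms of $x$ and $y$. We get analytic maps $\Fr$ and $\tau_\xi$, each defined on some $U_H$, such that
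\[
\Fr(\pi(q,m))=\pi(q^p,m),\qquad\tau_\xi(\pi(q,m))=\pi(\xi q,m).
\]
Since $\pi(q,0)=(q,0)$ and $\dot y=p\log q$, we have
\begin{equation}\label{eq:Fr}
\Fr^*x=x^p+ya,\qquad\Fr^*y=py+y^2b\qquad(a,b\in\A).
\end{equation}
Near the boundary, $|y_m(q)|=|w|^{p^{v(m)+1}}$ and $|y_m(q^p)|=|y_m(q)|^p$. Letting $m\to0$, we see that $\Fr^*y$ is congruent modulo $\varpi$ to a unit times $y^p$.

We let these maps act diagonally on $\UU_h$. Then $\Fr$ is finite, and the $\tau_\xi$ define an action of $\mu_{p^\infty}$ on germs. A germ is \emph{invariant} if it is fixed by this action. Images of invariant germs under $\Fr$ are invariant. So are their irreducible components, because $\mu_{p^\infty}$ is divisible. Examples are $\{y=0\}$, $\{y'=0\}$ and
\[
\TT=\{y=y'=0\},\qquad\DD=\{x=x',\ y=y'\},\qquad\TT_c=\TT\cap\{x'=cx\},
\]
where $c$ is a constant with $|c-1|<1$.

\subsection{Invariant germs}

The first two lemmas will show that the invariant germs we meet have a Frobenius image which intersects $\TT$.

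\begin{lemma}\label{lem:thick}
Let $V$ be an irreducible germ such that $y$ is not nilpotent in $\A_V/\varpi$. Then $\Fr^tV$ meets $\{y=0\}$ for some $t$.
\end{lemma}

\begin{proof}
Put $Y_t=(\Fr^t)^*y$ and $\Psi_t=Y_t/Y_{t-1}$. By \eqref{eq:Fr}, $\Psi_t\equiv p\pmod{Y_{t-1}}$. Modulo $\varpi$, the element $\Psi_t$ is a unit times a positive power of $y$. If the lemma fails, then every $\Psi_t$ is a unit in $\A_V[1/p]$.

Let $R$ be the normalization of a component of the completion of $\A_V$ on which $y$ is not nilpotent modulo $\varpi$. The divisor of $\Psi_t$ in $R$ is supported on the height one primes $\mathfrak{q}$ which contain both $p$ and $y$. For such a prime we have $Y_{t-1}\in\mathfrak{q}^t$, so $\Psi_t$ and $p$ have the same order at $\mathfrak{q}$ for large $t$. Thus the $\Psi_t$ generate a single ideal for large $t$. They converge to $p$ in the maximal-adic topology, so $p$ generates the same ideal, by the Artin--Rees lemma. Then every minimal prime over $p$ contains $y$, a contradiction.
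\end{proof}

We need the shape of $\pi$ near $(\zeta,0)$, where $\zeta$ has level $r$. Write $q=\zeta\gamma^\kappa$ and $x=\zeta\gamma^\sigma$. By (Y1), \eqref{eq:dot} and Lemma \ref{lem:index}(1),
\begin{equation}\label{eq:local}
y=m(\kappa-p^{1-r}m)\,g(\kappa,m),\qquad\sigma=\kappa-2p^{1-r}m+O(m\kappa,m^2),
\end{equation}
where $g$ is analytic and $|g|=|p|^2$ near the origin.

\begin{lemma}\label{lem:thin}
Let $V\subset\{y'=0\}$ be an invariant irreducible germ such that $y$ is nilpotent in $\A_V/\varpi$. Then $\Fr^tV\subset\TT$ for some $t$.
\end{lemma}

\begin{proof}
On $V$, the function $|y|$ is bounded by a constant less than $1$. By \eqref{eq:Fr}, we may replace $V$ by a Frobenius image and assume $|y|\leq|p|^2$. Suppose that $y$ does not vanish on $V$. We will continue a translate of a curve in $V$ to a point at which $|y|$ is too large.

Choose an irreducible curve $X\subset V$ on which $y\neq0$. Fix $h$ so large that $V$ is closed in $\UU_h$ and $X$ is finite over $\W_h$. We may also assume that, on $X$, we have $|y|\geq|p|^N$ for an integer $N$, and $|x'-x|$ is bounded away from $1$.

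Consider the region $|y|\leq|p|^2$, $y'=0$. By \eqref{eq:Fr}, if $h$ is large, $\Fr$ is the map $(x,y,x')\mapsto(x^p,py,x'^p)$ there, up to a change of coordinates which preserves $|y|$ and moves $x$ by at most $|p|^{1/2}$. Let $V_t$ and $X_t$ be the images under $\Fr^t$ of the parts of $V$ and $X$ over $\W_{h+t}$. Then $V_t$ is closed in $\UU_h$, and $X_t$ is finite over $\W_h$. Moreover
\begin{equation}\label{eq:sizes}
|y|\leq|p|^{t+2}\ \text{ on }V_t,\qquad|y|\geq|p|^{t+N}\ \text{ on }X_t,
\end{equation}
and $x'-x$ tends to $0$ uniformly on $X_t$ as $t\to\infty$.

Fix $\zeta$ of level $r=h+2$, and fix $\xi$ such that $\xi\zeta$ has level $r+2N$. Let $A\subset\W_h$ be a closed annulus which contains $\zeta$ and $\xi\zeta$, and whose outer part lies in the region where $\tau_\xi$ is defined. From $A\cap\xi^{-1}A$ remove a fixed small open disc around each root of unity other than $\zeta$. Around $\zeta$, remove the disc $|\sigma|^2<|p|^{t-r}$. For large $t$, what remains is a connected affinoid $A_t$.

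For large $t$, each point of $X_t$ over $A_t$ has $(x,y)=\pi(q,m)$ for a unique pair $(q,m)$ close to $(x,0)$, and this pair depends analytically on the point. Away from $\zeta$ this is the inverse function theorem, as $\dot y\neq0$. Near $\zeta$ it follows from \eqref{eq:local} by successive approximation, because $|y|\leq|p|^{r+2}|\sigma|^2$. There we get
\[
|\kappa|=|\sigma|,\qquad|m|=|y|/|p^2\sigma|.
\]
Both $m$ and $q-x$ tend to $0$ uniformly as $t\to\infty$. So
\[
\Theta=\big(\pi(\xi q,m),(\xi x',0)\big)
\]
is an analytic map from $X_t|_{A_t}$ to $\UU_h$. Over the outer part of $A$ it equals $\tau_\xi$, so there it takes values in $V_t$, by invariance. Every component of $X_t|_{A_t}$ surjects onto $A_t$. Hence $\Theta$ takes values in $V_t$ everywhere.

Now take a point with $|\sigma|^2=|p|^{t-r}$. There
\[
|p^{1-r}m/\kappa|=|y|/|p|^{t+1}\geq|p|^{N-1}.
\]
Apply \eqref{eq:local} at $\xi\zeta$. The term $p^{1-r-2N}m$ dominates $\kappa$, and we obtain
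\[
|y\circ\Theta|=|y|\cdot|p^{1-r-2N}m/\kappa|\geq|p|^{t-1}.
\]
This contradicts \eqref{eq:sizes}.
\end{proof}

Suppose now that a germ contains $\TT_c$. For $\zeta$ of large level, define a map near the origin of affine $4$-space by
\[
\Pi_\zeta(\kappa,m,\kappa',m')=\big(\pi(\zeta\gamma^\kappa,m),\pi(c\zeta\gamma^{\kappa'},m')\big).
\]

\begin{lemma}\label{lem:transport}
Let $V$ be an invariant irreducible germ containing $\TT_c$. There is an analytic germ $\V$ at the origin, of pure dimension $\dim V$, such that $\Pi_\zeta(\V)\subset V$ for all $\zeta$ of large level.
\end{lemma}

\begin{proof}
Over a closed annulus $A$, consider the map $(q,m,q',m')\mapsto(\pi(q,m),\pi(q',m'))$, for $m$, $m'$ and $q'-cq$ small. Let $\widetilde V$ be the preimage of $V$. It contains the curve $X=\{m=m'=0,\ q'=cq\}$. The map is a local isomorphism at a general point of $X$. So the branches of $\widetilde V$ which contain $X$ have dimension $\dim V$.

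Fix $\zeta_1$ of large level, and let $\V$ be such a branch at $q=\zeta_1$. Given $\zeta=\xi\zeta_1$ of higher level, choose $A$ containing $\zeta$ and $\zeta_1$, and reaching the region where $\tau_\xi(V)\subset V$. Over the connected affinoid $A\cap\xi^{-1}A$, the branch $\V$ lies in an irreducible component of $\widetilde V$, and this component contains all of $X$. The translation $(q,q')\mapsto(\xi q,\xi q')$ maps a nonempty open part of the component into $\widetilde V$. Therefore it maps the whole component into $\widetilde V$.
\end{proof}

\begin{prop}\label{prop:classification}
Let $V$ be an invariant irreducible germ which meets $\TT$. Then some $\Fr^tV$ is one of $\TT_c$, $\DD$, $\TT$, $\{y=0\}$, $\{y'=0\}$ and the whole space.
\end{prop}

\begin{proof}
On an invariant curve in $\TT$, the symmetric functions of the values of $x'/x$ are bounded functions of $x$ which are invariant under $\mu_{p^\infty}$. They are constant, because a nonzero bounded function has no zeros near the boundary. So the invariant irreducible curves in $\TT$ are the $\TT_c$. This settles the case $V\subset\TT$.

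We may now assume that $\dim V$ is $2$ or $3$. After applying a power of $\Fr$, we may assume that $V$ contains a curve $\TT_c$ with $c=1$ or $\log c\neq0$. By symmetry we may assume that $y\neq0$ on $V$. Let $\V$ be as in Lemma \ref{lem:transport}, and put
\[
\V_r=\V\cap\{m=p^{r-1}\kappa\}.
\]
Then $\dim\V_r\geq\dim V-1$. If $\zeta$ has large level $r$, then $\Pi_\zeta$ maps $\V_r$ into $V\cap\{y=0\}$, with first coordinate $x=\zeta\gamma^{-\kappa}$. Let $o_\zeta=\Pi_\zeta(0)\in\TT_c$.

\emph{Case 1: $V$ contains $\TT$.} Then $\dim V=3$, and $\TT$ is a component of $V\cap\{y=0\}$. We are free to choose $c$ so that $\log c\neq0$ and $\TT_c$ lies on no other component. For large $r$, we have $V\cap\{y=0\}=\TT$ near $o_\zeta$. As $\log c\neq0$, the equation $y'=0$ means $m'=0$. So $\V_r$ is the plane $\{m=p^{r-1}\kappa,\ m'=0\}$. As this holds for all large $r$, the germ $\V$ contains $\{m'=0\}$. Hence $V=\{y'=0\}$.

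\emph{Case 2: $V$ does not contain $\TT$.} For large $r$ we have $V\cap\TT=\TT_c$ near $o_\zeta$. Let $\ell_r$ be the line $\{m=p^{r-1}\kappa,\ m'=0,\ \kappa'=-\kappa\}$. If $\V$ contained $\ell_r$ for infinitely many $r$, it would contain the plane $\{m'=0,\ \kappa'=-\kappa\}$. The line $m=0$ in this plane would then give points of $V\cap\TT$ outside $\TT_c$. So $\ell_r\not\subset\V$ for large $r$.

If $\dim V=3$, then $\V_r\cap\{m'=0\}$ has positive dimension and maps into $\TT_c$. So it equals $\ell_r$, which is impossible.

If $\dim V=2$, then $V\cap\{y=0\}$ is a curve, so it equals $\TT_c$ near $o_\zeta$. Thus $\V_r$ maps into $\TT_c$. By \eqref{eq:local}, $\V_r$ contains either $\ell_r$ or, when $c=1$, the line $\{m=m'=p^{r-1}\kappa,\ \kappa'=\kappa\}$. The second alternative must hold for all large $r$. So $\V$ contains the plane $\{m=m',\ \kappa=\kappa'\}$, and $V=\DD$.
\end{proof}

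\subsection{Zeros of parallel weight}

\begin{theorem}\label{thm:MM}
Let $\mathcal{F}$ be a finite set of fern functions of two variables and depth $0$. Let $\Sigma$ be a set of quadruples $(\zeta,k,m,m')$, with $k\geq1$, $m,m'\in\NN$ and $\zeta$ of some level $r\geq1$. Assume the following for each element of $\Sigma$.
\begin{enumerate}
\item[(a)] Every $f\in\mathcal{F}$ satisfies $f_{m,m'}(\zeta\gamma^k,\zeta\gamma^k)=0$.
\item[(b)] For each $e\in\{0,2\}$, some $f\in\mathcal{F}$ satisfies $f_{m,m'+ep^{r-1}}(\zeta\gamma^k,\zeta\gamma^{k+2})\neq0$.
\end{enumerate}
Then there is $C$ such that $-C\leq m-m'\leq C$ for all elements of $\Sigma$ with $r>C$ and $k>C$.
\end{theorem}

\begin{proof}
We may enlarge $\Sigma$ so that it is stable under Galois conjugation of $\zeta$ over $L$. By the compactness of $\Zp^2$, it suffices to prove the following for each $(m_0,m_0')\in\Zp^2$: if $(m,m')$ is close to $(m_0,m_0')$, and $r$ and $k$ are large, then $m-m_0=m'-m_0'$. We shift the indices so that $m_0=m_0'=0$. The indices are now $p$-adic integers.

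Let $\Sigma_h$ be the set of points $(\pi(\zeta\gamma^k,m),\pi(\zeta\gamma^k,m'))$ coming from elements of $\Sigma$ with $r>h$ and $m,m'\in p^h\Zp$. By Lemma \ref{lem:index}(2), each $\UU_H$ contains $\Sigma_h$ for large $h$. Let $\mathcal{I}\subset\A$ be the ideal of functions which vanish on $\Sigma_h$ for large $h$. By Proposition \ref{prop:extension} and (a), we may regard $\mathcal{F}$ as a subset of $\mathcal{I}$.

Since $\A$ is Noetherian, the germ defined by $\mathcal{I}$ contains $\Sigma_h$ for large $h$. It is invariant, because $\xi\zeta$ is conjugate to $\zeta$ over $L$ when $r$ is large compared with the level of $\xi$. Let $V$ be one of its components. For every $h$, the points of $\Sigma_h\cap V$ are Zariski dense in $V$.

We claim that some $\Fr^tV$ meets $\TT$. Suppose first that $y'$ is not nilpotent in $\A_V/\varpi$. By Lemma \ref{lem:thick}, some $\Fr^tV\cap\{y'=0\}$ has a component. Applying Lemma \ref{lem:thick} or Lemma \ref{lem:thin} to this component proves the claim. The same works with $y$ and $y'$ exchanged.

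Suppose next that both are nilpotent. Then $|y|$ and $|y'|$ are bounded away from $1$ on $V$. By (Y3), there is $t$ such that $v(m),v(m')\geq r-t$ on $\Sigma_h\cap V$. The images of these points under $\Fr^t$ satisfy $|y|,|y'|\leq|p|^{r-t}$, again by (Y3), and $r$ is unbounded. So no power of $p$ lies in the ideal $(y,y')$ of $\A_{\Fr^tV}$. This proves the claim.

We now apply Proposition \ref{prop:classification}. By (Y1), a point of $\Sigma_h$ has $y=0$ if and only if its image under $\Fr^t$ does, and likewise for $y'$. So if $\Fr^tV$ is $\TT$, $\{y=0\}$, $\{y'=0\}$ or the whole space, then $V=\Fr^tV$, by density and dimension. In that case take a point of $\Sigma_h\cap V$. Replace $(k,m')$ by $(k+2,m'+ep^{r-1})$ in its second factor, with $e=2$ if $m'=kp^{r-1}$ and $e=0$ otherwise. By (Y1) the new point still lies on $V$, which contradicts (b).

If $\Fr^tV=\DD$, then $m=m'$ on $\Sigma_h\cap V$ by (Y2). If $\Fr^tV=\TT_c$, then $m,m'\in\{0,kp^{r-1}\}$ by (Y1). So either $m=m'$, or $c=\gamma^{\pm2kp^t}$, which determines $k$.
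\end{proof}

\section{Rigidity of Bianchi families}

\subsection{Slopes of cusp forms}

Let $f\in\mathcal{S}(k,\psi)$, where $\zeta=\psi(\gamma)$ has level $r$. The local components of $f$ at $\p$ and $\p'$ are unitary principal series whose inducing characters have ramified ratio. So these characters are unitary. Hence $a(f)$ and $a'(f)$ are algebraic integers with $a\bar a=a'\bar a'=p^k$ in every complex embedding. In particular, $u(f)$ is a unit away from $p$, and its complex conjugates all have absolute value $1$. The group $\mathrm{Gal}(\overline{\Q}/\Q)$ permutes the sets $\mathcal{S}(k,\psi)$, compatibly with $a$, $a'$ and $\psi$.

We twist $f$ by a $p$-adic character of $\Q$ unramified outside $p$, composed with the norm, so that its central character lies in a finite set independent of $k$ and $\psi$. This changes neither $a(f)$ nor $a'(f)$. Fix one of these central characters. Let $N$ be the dual of the unit ball in the corresponding part of the completed cohomology $\widetilde H^1$ of tame level $\n$. It is a module for $G\times G$ which is finitely generated over $\OO[[K\times K]]$, and the locally algebraic vectors of $N^*$ come from classical cohomology \cite{Em1}. By Harder \cite{Har}, cuspidal cohomology has parallel weight. The remaining classes are induced from algebraic Hecke characters, so their slopes are extremal. We obtain the following statement.

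\begin{enumerate}
\item[$(*)$] The space $N^*$ contains no locally algebraic principal series of weight $(\zeta\gamma^k,\zeta\gamma^{k+2})$ whose second slope lies in $(0,k+2)$.
\end{enumerate}

The module $N$ is a finite sum over pairs of blocks. We replace it by one summand. With the notation of \S\ref{ss:blocks}, put
\[
Q=P\ho P',\qquad\mathbf{E}=E\ho E',\qquad\mathbf{Z}=Z\ho Z',\qquad\mathbf{m}=\Hom_{G\times G}(Q,N).
\]
Since $N$ has finite cosocle, $\mathbf{m}$ is a finite $\mathbf{Z}$-module. By (P4), each $f$ which contributes to $N$ and has both slopes in $(0,k)$ defines a prime $z_f$ in the support of $\mathbf{m}$, at which $\mathbf{E}$ is Azumaya. Assume that there are such forms, and let $\fa\subset\mathbf{Z}$ be the intersection of all the $z_f$.

\begin{lemma}\label{lem:M}
There are $g_1,g_2\in\fa$ such that $M=Q/(g_1,g_2)$ is finite projective over $K\times K$.
\end{lemma}

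\begin{proof}
Let $J\subset\mathbf{E}$ be the annihilator of $\mathbf{m}$. Then $\mathbf{E}/J$ embeds in a finite power of $\mathbf{m}$. By (P1), $Q/JQ$ embeds in a finite power of $N$. So it is finitely generated over $\OO[[K\times K]]$.

By (P2), $\mathbf{Z}$ is a normal domain and $\mathbf{E}$ is an order in a central simple algebra. The reduced characteristic polynomial of an element of $J$ therefore has coefficients in $\mathbf{Z}$. The element vanishes in the fibre of $\mathbf{E}$ at each $z_f$, so the non-leading coefficients lie in $\fa$. By the Cayley--Hamilton theorem, the image of $J$ in the Noetherian ring $\mathbf{E}/\fa\mathbf{E}$ is nil, hence nilpotent. So $Q/\fa Q$ is finitely generated as well.

By (P3), the sum of the $Q(\sigma)$ is a Cohen--Macaulay $\mathbf{Z}$-module of dimension two. Its quotient by $\fa$ has finite length. We choose $g_1,g_2\in\fa$ to be a system of parameters for it.
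\end{proof}

The overconvergent forms of $M$ have weights $(\epsilon,q;\epsilon',q')$ and carry commuting operators $U,U'$. A \emph{type} consists of $\epsilon$, $\epsilon'$ and two sets $\Omega,\Omega'$, each equal to $(0,1)$ or to $\{1\}$. There are finitely many types. For a given type and $m,m'\in\NN$, let $\MM_{m,m'}(q,q')$ be the space of forms of weight $(\epsilon\omega^m,q;\epsilon'\omega^{m'},q')$ whose reduced slopes lie in $m+\Omega$ and $m'+\Omega'$.

\begin{lemma}\label{lem:bundles}
The $\MM_{m,m'}$ are vector bundles on $\W_0^2$, of a rank independent of $m$ and $m'$. For $g\in\mathbf{Z}$, the functions $\det(g\mid\MM_{m,m'})$ form a fern function of two variables and depth $0$.
\end{lemma}

\begin{proof}
Choose $\lambda\in Z$ which is a parameter on every nonzero $P(\sigma)$. An eigenform of $M$ is also an eigenform of $P\ho P'$. Evaluating it in the second factor gives an eigenform of $P$. So the eigenvariety of $M$ maps to the spectral variety of Proposition \ref{prop:halo} for $P$, and similarly for $P'$.

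The conditions on the reduced slopes therefore define an open and closed part of this eigenvariety. The slope of the compact operator $UU'$ is bounded on this part. So the part is finite over $\W_0^2$, and its forms make up a vector bundle.

By (H1), $\theta^k$ is a $\mathbf{Z}$-linear isomorphism from $\MM_{m+kp^{r-1},m'}(\zeta\gamma^k,q')$ to $\MM_{m,m'}(\zeta\gamma^{-k},q')$. The same holds in the second variable. This gives \eqref{eq:node}, and the case $r=k=1$ shows that the rank is constant. Finally, the eigenvalues of $g$ have absolute value at most $1$.
\end{proof}

\begin{theorem}\label{thm:slopes}
There is $C$ with the following property. If $\psi$ has order $p^r$ with $r>C$, and $k$ is large enough in terms of $\psi$, then $-Cp^{-r}\leq v(u(f))\leq Cp^{-r}$ for all $f\in\mathcal{S}(k,\psi)$.
\end{theorem}

\begin{proof}
\emph{Both slopes lie in $(0,k)$.} Fix $N$ and a type. Let $\Sigma$ consist of the quadruples $(\zeta,k,m,m')$ given by the weights and reduced slopes of the forms $f$ of this type. Since $M^*[z_f]=Q^*[z_f]$, the space $\MM_{m,m'}(\zeta\gamma^k,\zeta\gamma^k)$ contains an eigenvector with eigenvalues $z_f$, $a(f)$ and $a'(f)$.

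Let $d$ be the rank of the bundles, and let $h_0,\dots,h_n$ generate $\fa$. Let $\mathcal{F}$ consist of the determinants of $\sum_ij^ih_i$ for $j=0,\dots,dn$. These vanish simultaneously at a point exactly when some system of eigenvalues in the fibre kills $\fa$. So condition (a) of Theorem \ref{thm:MM} holds.

Suppose that (b) fails. Then $M$ has an eigenform of weight $(\zeta\gamma^k,\zeta\gamma^{k+2})$, with slopes in $(0,k)$ and $(0,k+2)$, on which $\mathbf{Z}$ acts through a point $z\supset\fa$. The form is classical by (H1). By (P4), $\mathbf{E}$ is Azumaya at $z$, and its simple module there corresponds to the completion $\Pi\ho\Pi'$ of the associated principal series. The point $z$ lies in the support of $\mathbf{m}$, because the $z_f$ do. Hence $N^*$ contains $\Pi\ho\Pi'$, contrary to $(*)$.

Theorem \ref{thm:MM} now bounds $m-m'$. This is the assertion, since $p^{r-1}v(u(f))$ differs from $m-m'$ by at most $1$.

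\emph{Exactly one slope lies in $(0,k)$.} Complex conjugation replaces each slope $s$ by $k-s$. So by symmetry we may assume $v(a(f))=0$. We repeat the construction with $N$ replaced by the dual of the ordinary part \cite{Em2} of $N^*$ for the first factor, with $\epsilon$ fixed. This is finitely generated over $\Lambda[[K]]$, where $\Lambda=\OO[[q-1]]$. In the first factor, we replace each of $P$, $E$ and $Z$ by $\Lambda$.

The proofs of Lemmas \ref{lem:M} and \ref{lem:bundles} apply, now with a single parameter $g_1$. They give functions $g_{m'}(q,q')$ on $\{|q-1|<1\}\times\W_0$, bounded by $1$, which satisfy \eqref{eq:node} in the second variable. Let $\mathcal{F}$ consist of the fern functions $g_{m'}(x_m(q),q')$, and give each $f$ the index $m=0$. Condition (a) holds as before. So does (b), because an ordinary eigenvector of weight $\zeta\gamma^k$ is locally algebraic, and $(*)$ applies. Theorem \ref{thm:MM} then bounds $m'$, as required.

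\emph{Neither slope lies in $(0,k)$.} We must exclude the slopes $(0,k)$ and $(k,0)$. By symmetry, consider the first. By (H2), $f$ has an ordinary refinement of weight $(\zeta\gamma^k,\zeta^{-1}\gamma^k)$. The cuspidal nearly ordinary Hecke algebra is a finite torsion module over $\OO[[q-1,q'-1]]$ \cite{Hi1}. So a fixed nonzero power series vanishes at all such weights. If this happens for infinitely many $k$ with $\zeta$ fixed, then the series is divisible by $q-\zeta^2q'$. That is possible for only finitely many $\zeta$.
\end{proof}

\subsection{The product formula}

\begin{theorem}\label{thm:finite}
If $\psi$ has order $p^r$ with $r$ large, then $u(f)$ takes only finitely many values on $\bigcup_k\mathcal{S}(k,\psi)$. For large $k$, its logarithmic Weil height is at most $Cp^{-r}$, with $C$ independent of $r$.
\end{theorem}

\begin{proof}
The bound on the height follows from Theorem \ref{thm:slopes}, applied to all conjugates of $f$. By Northcott's theorem, it remains to bound the degree of $u(f)$ independently of $k$. Let $u_1,\dots,u_D$ be the conjugates of $u(f)$ over $\Q(\zeta)$. They are values of $u$ on $\mathcal{S}(k,\psi)$. Take $k$ large, and put $q=\zeta\gamma^k$. Below, the constants $c>0$ and $C$ are independent of $r$ and $k$.

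By Theorem \ref{thm:slopes}, a form with a slope $0$ or $k$ has bounded slopes, up to complex conjugation. The number of such forms is bounded independently of $k$, because their weights lie in a compact set. So we may assume that at least $D/2$ of the $u_i$ come from forms with both slopes in $(0,k)$. These $u_i$ are eigenvalues of $U/U'$ on spaces $\MM_{m,m+n}(q,q)$, where the module $N$, the type and the integer $n$ range over a fixed finite set.

Apply $\theta^k$ in both variables at once. This preserves $U/U'$. So the coefficients of the characteristic polynomial of $U/U'$ on $\MM_{m,m+n}(q,q)$ are fern functions of $(q,m)$. By Lemma \ref{lem:index}(2) and the continuity of roots, for each $0\leq j<r$ the roots of all these polynomials lie in at most $Cp^j$ discs of radius $|w|^{cp^j-C}$.

By the Cauchy--Schwarz inequality, at least $D^2/(4Cp^j)-D$ ordered pairs $i\neq l$ satisfy $v(u_i-u_l)\geq(cp^j-C)v(w)$. All pairs satisfy $v(u_i-u_l)\geq-Cv(w)$. Put $\Delta=\prod_{i\neq l}(u_i-u_l)$. Summing over $j$, we obtain, with new constants,
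\[
v(\Delta)\geq v(w)\big((cr-C)D^2-Cp^rD\big).
\]

On the other hand, $\Delta$ is a nonzero element of $\Q(\zeta)$ which is integral away from $p$. Its complex absolute values are at most $D^D$, by Hadamard's inequality. There is a single prime above $p$ in $\Q(\zeta)$, so the product formula gives $v(\Delta)\leq D\log D/\log p$. If $cr>C$, these two inequalities bound $D$ in terms of $r$.
\end{proof}

\subsection{Application to the Bianchi eigenvariety}

\begin{theorem}\label{thm:main}
On every parallel family $\mathcal{X}$, the function $u=U_\p/U_{\p'}$ is constant, and its value is a root of unity.
\end{theorem}

\begin{proof}
The curve $\mathcal{X}$ is finite over an irreducible component of a Fredholm hypersurface over a disc of parallel weights \cite{Han}. So its image in that disc is Zariski open \cite[\S1.3]{CoM}. Fix $\psi$ of large order $p^r$. There is then an affinoid in $\mathcal{X}$ which contains points of weight $(k,\psi)$ for infinitely many $k$.

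The slopes are bounded on this affinoid, so these points are classical for large $k$ \cite{Han}. If such a point is not cuspidal, then both its slopes are $0$, and $u$ is a value of a finite order character of conductor dividing $\n$. If it is cuspidal, then Theorem \ref{thm:finite} applies.

So $u$ takes finitely many values on an infinite subset of an affinoid curve. As $\mathcal{X}$ is irreducible, $u$ is constant. Its value is an algebraic number of height at most $Cp^{-r}$, for every large $r$. By Kronecker's theorem it is a root of unity.
\end{proof}

\begin{cor}\label{cor:main}
Let $f$ be a genuine newform. For all split primes $p$ outside a set of density zero, no $p$-stabilization of $f$ lies on a parallel family. For these $p$, a Hida family through $f$ contains only finitely many cuspidal classical points of any given level.
\end{cor}

\begin{proof}
Fix an $\ell$-adic representation $\rho$ attached to $f$, and let $\rho'$ be its conjugate under $\mathrm{Gal}(F/\Q)$. Since $f$ has no complex multiplication, the projective image of $\rho$ is Zariski dense in $\PGL_2$ \cite[\S7.1]{ACC}.

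We claim that the image of $(\rho,\rho')$ is Zariski dense in $\PGL_2\times\PGL_2$. If not, Goursat's lemma shows that the projectivization of $\rho$ extends to $\mathrm{Gal}(\overline{\Q}/\Q)$. By Tate's lifting theorem, $\rho'\cong\rho\otimes\eta$ for a character $\eta$ which is trivial on the ideles of $\Q$. Comparing determinants shows that $\eta$ has finite order. By Hilbert's Theorem 90, $\eta$ is the quotient of a Hecke character by its conjugate. So a twist of $f$ is invariant under $\mathrm{Gal}(F/\Q)$, and is therefore a base change. This proves the claim.

Let $p\geq5$ be split and prime to the level of $f$. Let $\alpha,\beta$ and $\alpha',\beta'$ be the Hecke roots of $f$ at $\p$ and $\p'$. Suppose that the stabilization $(\alpha,\alpha')$ lies on a parallel family. Then $\alpha/\alpha'$ is a root of unity by Theorem \ref{thm:main}, and hence so is $\beta/\beta'$. They lie in a number field of bounded degree. So $(\alpha/\beta)^n=(\alpha'/\beta')^n$ for some $n\geq1$ independent of $p$. This confines the image of $\mathrm{Frob}_\p$ to a fixed proper, closed, conjugation invariant subvariety of $\PGL_2\times\PGL_2$. Such primes have density zero by the Chebotarev density theorem.

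Finally, a Hida family through $f$ is finite over an irreducible curve in the formal weight space \cite{Hi1}. The weights of the cusp forms of a given level lie on finitely many translates of the parallel line by characters of finite order. If there are infinitely many such points on the family, then the curve is a component of one of these translates. Since it contains the weight of $f$, the family is parallel.
\end{proof}

\end{document}
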